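\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tk}{\tilde k}
\newcommand{\hk}{\hat k}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{On the Universality of Blow-up for the De Gregorio Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The De Gregorio model of the 3D Euler equations has an expanding self-similar singularity on the real line. Convergence to its profile has been known only for data close to that profile, and the proof of its stability is computer-assisted. We remove the closeness assumption. Every smooth, compactly supported, odd solution which is non-positive on the right half line and has non-zero slope at the origin blows up in finite time and, after rescaling, converges uniformly to this profile. If the slope vanishes, the solution is global. The proof needs no computer. It rests on a singularly weighted relative entropy which is monotone for data of any size.
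\end{abstract}

\section{Introduction}

The De Gregorio model \cite{DG} on the real line is
\begin{equation}\label{DG}
\omega_t+u\omega_x=u_x\omega,\qquad u_x=H\omega=\frac1\pi\,{\rm P.V.}\int_\R\frac{\omega(y)}{x-y}\,dy,\qquad u(t,0)=0.
\end{equation}
It is obtained by adding convection to the Constantin-Lax-Majda equation \cite{CLM}, and it retains the competition between convection and vortex stretching of the 3D Euler equations.

Lei, Liu and Ren \cite{LLR} proved global regularity for vorticity of one sign. For odd vorticity, Chen, Hou and Huang \cite{CHH} discovered a self-similar solution
\begin{equation}\label{SS}
\omega(t,x)=\frac1{c_*(T-t)}\,\Omega_*\big(c_*(T-t)x\big).
\end{equation}
Here $c_*>0$, and $\Omega_*$ is odd, supported in $[-1,1]$ and negative on $(0,1)$, with $\Omega_*'(0)=-1$. They showed with computer assistance that it is stable under small odd perturbations, and so obtained blow-up from smooth data. Huang, Tong and Wei \cite{HTW} identified $\Omega_*$ as the leading eigenfunction of a compact operator and proved its uniqueness among such profiles. No formula for it is known. Recently Huang and Li \cite{HL} gave an analytic proof of its stability up to finite codimension.

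These results concern a neighbourhood of $\Omega_*$. The same profile also emerges in simulations started from other data \cite{CHH,LSS}, which raises the question of whether it describes the singularity for large data. We answer this question in the whole class
$$\mathcal X=\{\omega\in C_c^\infty(\R):\ \omega\text{ is odd and }\omega\le0\text{ on }(0,\infty)\}.$$

\begin{thm}\label{main}
Let $\omega_{in}\in\mathcal X$ and $a=-\omega_{in}'(0)>0$. Then the smooth solution of \eqref{DG} has a finite maximal time $T$, and as $t\to T$,
$$\sup_{y\in\R}\Big|c_*(T-t)\,\omega\Big(t,\frac{y}{ac_*(T-t)}\Big)-\Omega_*(y)\Big|\to0,\qquad (T-t)H\omega(t,0)\to\frac{H\Omega_*(0)}{c_*}.$$
\end{thm}

\begin{rem}
The data may have any number of bumps and any zero set in $(0,\infty)$. To leading order, the singularity depends on them only through $T$ and $a$. We do not obtain a rate of convergence, and the proof uses both the symmetry and the sign condition.
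\end{rem}

The remaining data in $\mathcal X$ do not blow up, so Theorem \ref{main} describes every singularity in this class.

\begin{thm}\label{degenerate}
If $\omega_{in}\in\mathcal X$ and $\omega_{in}'(0)=0$, then the solution of \eqref{DG} is global.
\end{thm}

\begin{rem}
Hou, Qin and Song \cite{HQS} proved Theorem \ref{degenerate} under the additional assumption that $H\omega_{in}\le0$ at the positive zeros of $\omega_{in}$. We only remove that assumption.
\end{rem}

The proof of Theorem \ref{main} has two parts. Let $a=1$. The main one is to show that the relative entropy
\begin{equation}\label{F}
F(t)=\min_L\int_0^\infty\frac{\big(\omega(t,x)-L\Omega_*(x/L)\big)^2}{x^2|\omega(t,x)|}\,dx
\end{equation}
is non-increasing, with a coercive dissipation. The dissipation contains a positive quadratic form. Forms of this kind were introduced by Chen \cite{Chen} on the circle; see also \cite{HQS}. The second part is compactness. For this we use the identity for $\int\omega_x^2/\omega$ found in \cite{LLR}, together with a singular weight, as in the stability estimate of that paper. Weighted versions of this identity also appear in \cite{Chen}.

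For the periodic problem and for other strengths of convection we refer to \cite{CC,EJ,HQWW,JSS,OSW}. Section 2 gives pointwise bounds on the profile. In Section 3 we prove the monotonicity of \eqref{F}, and in Section 4 the two theorems. The Appendix contains the elementary estimates of explicit kernels needed in Section 3.

\section{The Self-similar Profile}

Throughout we write
$$f=-\omega,\qquad k=f/x,\qquad g=u/x,\qquad A=u_x(t,0),$$
and integrals without limits are over $(0,\infty)$. For odd $\omega$,
\begin{equation}\label{BS}
g(x)=\int\Gamma(x/y)k(y)\,dy,\qquad \Gamma(s)=\frac{\Lambda(s)}{\pi s},\quad \Lambda(s)=\log\Big|\frac{1+s}{1-s}\Big|,\qquad A=\frac2\pi\int k,
\end{equation}
and \eqref{DG} becomes
\begin{equation}\label{keq}
k_t=x(g_xk-gk_x).
\end{equation}
The kernel $\Gamma$ is positive. It increases on $[0,1)$ from $\Gamma(0)=2/\pi$ and decreases on $(1,\infty)$. For $k=\mathbf 1_{[0,x]}$, direct integration gives
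\begin{equation}\label{Theta}
-g'(y)=\Theta(x/y),\qquad \Theta(s)=\frac1\pi\Big(\frac{1+s^2}2\Lambda(s)-s\Big)>0.
\end{equation}

The function $S(s)=\Theta(s)/s$ satisfies $S(1/s)=S(s)$ and is $O(s^2)$ at $0$. Hence $S(x/y)$ is a positive symmetric Hilbert-Schmidt kernel on $(0,1)^2$. Let $1/\lambda$ be its largest eigenvalue and $\varphi>0$ the eigenfunction. The eigenvalue equation gives successively $\varphi\lesssim x^{1/2},x^{3/2},x^2$. Put $\nu=\varphi/x$, normalized so that $d\nu=\nu\,dx$ is a probability measure on $[0,1]$, and set
$$k_*(x)=\int_x^1d\nu\ \ (x\le1),\qquad k_*=0\ \ (x>1),\qquad f_*=xk_*.$$
Let $g_*,u_*,A_*$ correspond to $k_*$ by \eqref{BS}, and let $c_*=g_*(1)>0$. By \eqref{Theta},
\begin{equation}\label{profile}
-g_*'(y)=\int\Theta(x/y)\,d\nu(x)\quad(y>0),\qquad k_*=\lambda(g_*-c_*)\quad\text{on }[0,1].
\end{equation}
Thus $g_*'k_*-g_*k_*'=c_*\nu$, and \eqref{SS} solves \eqref{DG} with $\Omega_*$ the odd extension of $-f_*$. By the uniqueness in \cite[Theorem 1.1]{HTW}, this is the profile of the Introduction.

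\begin{lem}\label{shape}
The following hold on $(0,1]$.
\begin{itemize}
\item[(a)] $\nu(x)/x$ is decreasing, $\nu(x)\le4x$, and $\nu(1)\ge0.61$.
\item[(b)] $\nu(x)\ge\nu(y)$ whenever $\frac12\le x\le y$ and $y\ge\frac56$.
\item[(c)] $(1-x^2)(1-0.92x^2)\le k_*(x)\le\min\{1-x^2,\ (1-x)/x\}$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\int_0^1s^j\Lambda=1,\frac23,\frac{23}{45}$ for $j=1,3,5$. Hence $\pi\int_0^1\!\int_0^1S(x/y)x^iy^j=\frac16,\frac19,\frac7{90}$ for $(i,j)=(2,2),(2,4),(4,4)$. The trial function $5x^2-4x^4$ gives $1/\lambda\ge609/(670\pi)$, so $\lambda^2<12$.

As in \cite{HTW}, we derive an ODE. The even function $f_*'-\lambda(u_*'-c_*)$ vanishes on $(-1,1)$. Applying $H$, and using $Hf_*'=-u_*''$ and $Hu_*'=f_*$, we get
\begin{equation}\label{ODE}
f_*''+\lambda^2f_*=x\sigma(x),\qquad \sigma(x)=\frac{2\lambda^2}\pi\int_1^\infty\frac{c_*-u_*'(y)}{y^2-x^2}\,dy,\qquad |x|<1.
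\end{equation}
With $M_*=\int xf_*$ we have $c_*\ge\frac2\pi M_*$, and $-u_*'(y)\ge\frac2\pi M_*y^{-2}$ for $y\ge1$. So $\sigma$ is increasing on $[0,1)$ and $\sigma\ge16\lambda^2M_*/(3\pi^2)$. Duhamel's formula gives $f_*>\lambda^{-1}\sin\lambda x$ for $0<x\le\min\{1,\pi/\lambda\}$. Therefore $\lambda>\pi$, $M_*\ge\pi/\lambda^3$ and $\int f_*^2\ge\pi/(2\lambda^3)$. In particular $\sigma\ge\lambda^2/25$, and Duhamel's formula now gives
\begin{equation}\label{sinc}
k_*(x)\ge\frac1{25}+\frac{24}{25}\,\frac{\sin\lambda x}{\lambda x},\qquad x\le\pi/\lambda.
\end{equation}
Multiply $f_*''=-\lambda Hf_*'$ by $xf_*'$ and integrate over $(-1,1)$. Since $\int_\R xf_*'Hf_*'=\frac1{2\pi}(\int_\R f_*')^2=0$,
$$\nu(1)^2=f_*'(1^-)^2=\int f_*'^2\ge\pi^2\int f_*^2\ge\frac{\pi^3}{2\cdot12^{3/2}}>0.61^2.$$

Let $\mathcal A=\partial_x^2+\frac2x\partial_x-\frac2{x^2}$ and $\nu_1=-(\frac{\sin\pi x}{\pi x})'>0$. Then $\mathcal A\nu=-\lambda^2\nu-\sigma'$ by \eqref{ODE}, while $\mathcal Ax=0$ and $\mathcal A\nu_1=-\pi^2\nu_1$. For $v=2x$ and $v=\nu_1$ it follows that $(x^2(\nu'v-\nu v'))'<0$, so $\nu/v$ is decreasing. Both $v$ are probability densities on $[0,1]$, hence $k_*\le\int_x^1v$. This gives the upper bounds in (c). As $\nu'(0)=(\lambda^2-\sigma(0))/3<4$, it also completes (a).

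The identity $(x^2\nu_1')'=(2-\pi^2x^2)\nu_1$ shows that $\nu_1$ is unimodal. Also $\nu_1(\frac12)=\frac4\pi>1.27>\nu_1(\frac56)$. Thus (b) holds for $\nu_1$, and therefore for $\nu$.

Finally let $X=x^2$. For $X\le\frac34$, \eqref{sinc} and $\lambda^2<12$ give
$$k_*\ge1-1.92X+1.152X^2-0.33X^3+0.048X^4\ge1-1.92X+0.92X^2.$$
For $X\ge\frac34$ we use $k_*\ge\nu(1)(1-x)$ and $(1+x)(1-0.92X)<0.58$.
\end{proof}

\section{Monotonicity of the Relative Entropy}

\subsection{The entropy identity}

By the standard local theory (see \cite{CC,OSW}), $\omega_{in}\in\mathcal X$ gives a unique smooth solution on a maximal interval $[0,T)$, and $\|\omega\|_{H^1}$ is unbounded if $T<\infty$. If $\phi$ is the flow of $u$, then $\omega(t,\phi)=\phi_x\omega_{in}$. So the solution stays in $\mathcal X$ and $a=k(t,0)$ is conserved. When $a>0$ we replace $\omega$ by $a^{-1}\omega(t/a,x)$ and assume $a=1$.

Let $R(t)$ be the first positive zero of $f(t,\cdot)$. For $0<L<R(t)$ set
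$$\cF(t,L)=\int\frac{(\hk-k_*)^2}{\hk}\,\frac{dy}y,\qquad \hk(y)=k(t,Ly),$$
where the quotient means $\hk$ for $y>1$. This is the integral in \eqref{F}. For a function $k$, with $g$ given by \eqref{BS}, define
$$\cB(k)=-\int kg',\qquad p=\frac{k_*}k,\qquad \cD(k)=\cB(k)-g(0)+\int gp\,d\nu.$$
If $k(0)=1$, integration by parts gives
\begin{equation}\label{parts}
\int(g'k-gk')=g(0)-2\cB(k),\qquad -\int_0^1k_*^2\Big(\frac gk\Big)'=g(0)-2\int gp\,d\nu.
\end{equation}
Hence, by \eqref{keq} and scaling,
\begin{equation}\label{dF}
\partial_t\cF=-2L\,\cD(\hk),\qquad L\partial_L\cF=2\int\Big(\frac{k_*}{\hk}-1\Big)d\nu.
\end{equation}
As $L\to0$ we have $\cF\ge\int_L^\infty k/x\to\infty$. As $L\to R(t)$ we have $\partial_L\cF\to\infty$ by Fatou's lemma, because $k$ has at least a double zero at $R(t)$ and $\nu(1)>0$. Both limits are locally uniform in $t$. So $F(t)=\min_L\cF(t,L)$ is attained and is locally Lipschitz. If $L(t)$ denotes the smallest minimizer, then
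\begin{equation}\label{Fprime}
F'(t)=-2L(t)\cD(\hk)\quad\text{a.e.},\qquad \int\frac{k_*}{\hk}\,d\nu=1.
\end{equation}
The key estimate of the paper is the following.

\begin{prop}\label{coercive}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $k\ge0$ be smooth, even, compactly supported and positive on $[0,1]$, with $\int p\,d\nu=1$. Then $\tk=k-k_*$ satisfies
$$\cD(k)\ge\epsilon_0\Big(\cB(\tk)+\int\frac{\tk^2}k\min\{y^2,y^{-3}\}\,dy\Big)\ge0.$$
\end{prop}

\subsection{Positivity of the quadratic form}

\begin{lem}\label{mellin}
The form $\cB$ is non-negative on $L^2(0,\infty)$, and
$$\Big(\int bk\Big)^2\le\|b\|_*^2\,\cB(k),\qquad\text{where}\quad\|b\|_*^2=\int\Big(3b^2+\frac1{10}y^2b'^2\Big)dy.$$
\end{lem}

\begin{proof}
Extending $k$ evenly, we have $u_x=A-xHk$. Also $H|x|^\zeta=-\tan(\frac{\pi\zeta}2)x^\zeta$ for $x>0$ and $|{\rm Re}\,\zeta|<1$. So the maps $k\mapsto(A-g)/x$ and $k\mapsto-g'$ act on $x^\zeta$ as multiplication by
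\begin{equation}\label{symbols}
-\frac1{\zeta+2}\tan\frac{\pi\zeta}2\qquad\text{and}\qquad-\frac{\zeta+1}{\zeta+2}\tan\frac{\pi\zeta}2.
\end{equation}
By Plancherel's theorem for the Mellin transform on $\zeta=-\frac12+i\xi$, the symbol of $\cB$ is
$$\frac{n(\xi)}{\frac94+\xi^2},\qquad n(\xi)=\frac{\frac34+\xi^2+\xi\sinh\pi\xi}{\cosh\pi\xi},$$
and that of $\int y^2b'^2$ is $\frac14+\xi^2$. It suffices to prove $\frac94+\xi^2\le(3+\frac1{10}\xi^2)n(\xi)$ for $\xi\ge0$.

For $\xi\ge\frac32$ this follows from $n\ge\xi$ and $\xi^3\ge10(\xi-\frac32)^2$. For $\xi\le\frac32$ we claim $n\ge\frac34+\frac13\xi^2$. The function $(n-\frac34-\frac13\xi^2)\cosh\pi\xi$ vanishes at $0$, and its coefficient of $\xi^{2j}$ is
$$\frac{\pi^{2j}}{(2j)!}\Big(\frac{2j}\pi-\frac34-\frac{2j(2j-1)}{3\pi^2}\Big)+\delta_{j1}.$$
This is positive for $j=1,2,3$ and negative for $j\ge4$. So the function changes sign only once on $(0,\infty)$. It is non-negative at $\frac32$ because $n\ge\xi$, and the claim follows.
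\end{proof}

\subsection{Coercivity of the dissipation}

We split $\Gamma(x/y)$ into a regular part, a non-negative part, and a small negative part near the edge of the support. For $0<x<1$ write
$$X=x^2,\qquad Y=y^2,\qquad\alpha=1-X,\qquad z=1-y,$$
and let $y_0$ solve $y_0\artanh y_0=1$. Then $\Gamma(1/y_0)=2/\pi$ and $\frac56<y_0<\sqrt{0.7}$. With $\beta(y)=\frac2{3\pi}(y^{-2}-y^{-3})$, define
$$B(x,y)=\begin{cases}\min\big\{\frac{2\alpha Y}{\pi X},\ \frac6{5\pi}(1-\frac{36}{25}Y)\big\},&y\le\frac56,\\ 0,&\frac56<y\le1,\\ -\alpha\beta(y),&y>1.\end{cases}$$
For $y<1$ let $K(x,y)=\Gamma(x/y)-\Gamma(1/y)$, with positive and negative parts $K^\pm$. Put
$$N(x,y)=\begin{cases}K-B,&y\le y_0,\\ \Gamma(x/y)-\frac2\pi,&y_0<y<1,\\ \Gamma(x/y)-\frac2\pi-X\beta(y),&y>1.\end{cases}$$
We check that $N\ge0$. If $y<x$, then $K=\frac2\pi\sum_{j\ge1}\frac{Y^j(X^{-j}-1)}{2j-1}\ge\frac{2\alpha Y}{\pi X}$. If $x<y<1$, then $K\ge\frac2\pi(1-y\artanh y)$, and $y\artanh y\le\frac{36}{25}Y$ for $y\le\frac56$. Hence $K\ge B\ge0$ for $y\le y_0$. For $y_0<y<1$ we have $N\ge K^+$. For $y>1$ we use $\Gamma(s)\ge\frac2\pi(1+\frac13s^2)$ on $[0,1)$.

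Finally, set
\begin{gather*}
W(y)=\int\big(\Theta(x/y)-N(x,y)\big)\,d\nu(x),\qquad V(x)=\int_0^1(B-K^-)k_*\,dy,\\
U(x)=\frac12\|B(x,\cdot)\|_*^2+\int_{y_0}^1\frac{(K^-)^2k_*}W\,dy.
\end{gather*}
These functions do not depend on the solution. The next lemma is proved in the Appendix.

\begin{lem}\label{kernels}
There are constants $c>0$ and $\vartheta\in(0,1)$ such that $W(y)\ge c\min\{y^2,y^{-3}\}$, $V(x)\ge c\alpha$ and $U(x)\le\vartheta^2V(x)$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{coercive}]
Let $e(s)=s-1-\log s$. We use three elementary facts, valid for $p,h>0$:
\begin{gather}
(1-p)(h-1)\le e(p)+e(h),\label{young}\\
(1-p)^2\le\tfrac23(2p+1)e(p),\label{pinsker}\\
(h-1)^2\le2e(h)\ \ (h\le1),\qquad\log^2h\le2e(h)\ \ (h\ge1).\label{trunc}
\end{gather}
The difference of the two sides of \eqref{young} is $e(ph)$. For \eqref{pinsker}, note that $e(p)-\frac{3(p-1)^2}{2(2p+1)}$ has derivative $\frac{(p-1)^3}{p(2p+1)^2}$.

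Put $h=k/k_*$ and $E=k_*e(h)$ on $(0,1)$, and $E=k$ on $(1,\infty)$. Then $\tk^2/k=E+k_*e(p)$ on $(0,1)$. Let $\tilde g=g-g_*$. Since $-\int k_*g'=g(0)-\int g\,d\nu$, we have
$$\cD(k)=\cB(\tk)-\int\tk g_*'+\int(p-1)g\,d\nu.$$
By \eqref{profile} and $\int(1-p)\,d\nu=0$, this becomes
\begin{equation}\label{Dsplit}
\cD(k)=\cB(\tk)+\iint\Theta(x/y)E(y)\,d\nu(x)dy+\frac1\lambda\int k_*e(p)\,d\nu-\int(1-p)\tilde g\,d\nu.
\end{equation}
The last integral equals $\iint(1-p(x))\Gamma(x/y)\tk(y)\,d\nu(x)dy$. By the constraint, any function of $y$ may be subtracted from its kernel. We distinguish three ranges of $y$.

For $y\le y_0$ we replace $\Gamma$ by $B+N$. By \eqref{young},
$$(1-p)N\tk\le N\big(E(y)+k_*(y)e(p(x))\big).$$

For $y>1$ we again replace $\Gamma$ by $B+N$, and simply use $(1-p)N\tk\le NE$.

For $y_0<y<1$ we write $\tk=k_1+k_2$ with $k_2=E\,\mathbf 1_{\{h>1\}}$. Then $|k_1|\le\sqrt{2k_*E}$ by \eqref{trunc}. We replace $\Gamma$ by $K$ when it acts on $k_1$, and by $N$ when it acts on $k_2$. Since $N\ge K^+$ and $1-p\le1$,
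\begin{align*}
(1-p)(Kk_1+Nk_2)&=(1-p)\big(K^+\tk+(N-K^+)k_2-K^-k_1\big)\\
&\le NE+K^+k_*e(p)+|1-p|K^-\sqrt{2k_*E}.
\end{align*}

Now $\int_0^1Kk_*\,dy=k_*(x)/\lambda$ by \eqref{profile}. Inserting the three bounds in \eqref{Dsplit} and writing $Z=\cB(\tk)+\int WE$, we obtain
$$\cD(k)\ge Z+\int Ve(p)\,d\nu-\int|1-p|\Big(\Big|\int B\tk\,dy\Big|+\int_{y_0}^1K^-\sqrt{2k_*E}\,dy\Big)d\nu.$$
By Lemma \ref{mellin} and Cauchy-Schwarz, the bracket is at most $\sqrt{2U(x)Z}$. By \eqref{pinsker} and $\int\frac{2p+1}3\,d\nu=1$,
$$\int|1-p|\sqrt{2UZ}\,d\nu\le2\Big(Z\int Ue(p)\,d\nu\Big)^{1/2}\le\vartheta\Big(Z+\int Ve(p)\,d\nu\Big).$$
Hence $\cD(k)\ge(1-\vartheta)(Z+\int Ve(p)\,d\nu)$. We conclude from the lower bound for $W$ and from $V\nu\gtrsim\alpha x\ge x^2k_*$.
\end{proof}

\section{Convergence to the Profile}

From now on, constants may depend on the solution but not on $t$.

\subsection{Estimates along the flow}

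Write $D_t=\partial_t+u\partial_x$. The sign of the commutator in the next lemma goes back to \cite{BKP,PW}. Convexity along trajectories is also used for \eqref{DG} in \cite{HQS}.

\begin{lem}\label{riccati}
Fix $x$ and let $q(y)=\frac{u(y)-u(x)}{y-x}$. Then
\begin{equation}\label{ric}
D_tu_x=\tfrac12(u_x^2-f^2)-P,\qquad P(t,x)=\frac1\pi\int_\R qHq'=\frac1\pi\|q\|_{\dot H^{1/2}}^2.
\end{equation}
In particular $A'=\frac12A^2-P(t,0)$, and $f^{-1/2}$ is convex in $t$ along each trajectory on which $f>0$.
\end{lem}

\begin{proof}
Apply $H$ to \eqref{DG} and use $2H(\omega H\omega)=(H\omega)^2-\omega^2$. This gives the first identity with $P=\frac1\pi\int_\R qHu''$. Now $Hu''=(y-x)Hq''+2Hq'$ and $\int_\R(y-x)q'Hq'=0$, so an integration by parts gives the formula for $P$. Finally $D_tf=u_xf$, whence $D_t^2f^{-1/2}=(\frac14f^2+\frac12P)f^{-1/2}$.
\end{proof}

At $x=0$ we have $q=g$, and \eqref{ric} reads $\frac2\pi\int x(g'k-gk')=\frac12A^2-P$. This extends to $k_*$ by approximation in $H^1$. Together with \eqref{profile}, it gives
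\begin{equation}\label{stars}
P_*:=\frac1\pi\|g_*\|_{\dot H^{1/2}}^2=\frac12A_*^2-c_*A_*,\qquad 2\cB(k_*)=\frac1\lambda=A_*-c_*.
\end{equation}

Next let $x_0(t)\ge0$ be a trajectory and $M=\int_{x_0}^\infty f$. Then $M'=2\int_{x_0}^\infty fu_x$, where $u_x=\frac1\pi{\rm P.V.}\int(\frac1{y-x}+\frac1{y+x})f(y)\,dy$. The part $y<x_0$ contributes negatively. On $y>x_0$ the singular kernel cancels by antisymmetry. Since $\frac1{x+y}\le\frac1{4x}+\frac1{4y}$,
\begin{equation}\label{mass}
M'\le\frac M\pi\int_{x_0}^\infty k.
\end{equation}

The identity of \cite{LLR} rests on two facts: $D_tf_x=fu_{xx}$, and the flow transports the measure $dx/f$. We use them on the half line, setting $f_x^2/f=0$ where $f=0$. Since $k_x^2\le2\|k_{xx}\|_\infty k$, the limit
$$I(t)=\lim_{\epsilon\to0}\Big(\int_\epsilon^\infty\frac{f_x^2}f+a\log\epsilon\Big)$$
is finite. The time derivative of $\int_{\phi(t,\epsilon)}^\infty f_x^2/f$ is $2\int_{\phi(t,\epsilon)}^\infty f_xu_{xx}$. As $\epsilon\to0$ this tends to $-\frac2\pi\iint\frac{f'(x)f'(y)}{x+y}\le0$, while $\phi(t,\epsilon)/\epsilon\to\exp\int_0^tA$. Together with Cauchy-Schwarz, we get
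\begin{equation}\label{fisher}
I(t)\le I(0)+a\int_0^tA,\qquad f(x)^2\le\int_x^\infty f\cdot\int_x^\infty\frac{f_x^2}f.
\end{equation}
Both \eqref{mass} and \eqref{fisher} hold for $a=0$ as well.

Let again $a=1$. By \eqref{Fprime} and Proposition \ref{coercive}, with $\cD=\cD(\hk)$,
\begin{equation}\label{apriori}
F(t)\le F(0),\qquad\int_0^TL\cD\,dt<\infty.
\end{equation}
Both $\hk$ and $k_*^2/\hk$ are at most $2+(\hk-k_*)^2/\hk$. Hence $\int_0^{1/2}1/\hk\lesssim1$, and
\begin{equation}\label{average}
\int_0^xk\le(2+F(0))x\quad(x>0),\qquad A\gtrsim L.
\end{equation}

\begin{lem}\label{local}
Let $\rho\in C^1[t_0,T)$ be positive and satisfy $\rho(t_0)<R(t_0)$, $A\lesssim\rho$, and $g-\rho'/\rho\ge\epsilon\rho$ on $[0,\rho]$ for some $\epsilon>0$. Then for each $\theta<1$,
$$|k-1|\lesssim(x/\rho)^{1/2}\quad\text{on }[0,\theta\rho],\qquad\int_0^{\theta\rho}f_x^2\lesssim\rho.$$
\end{lem}

\begin{proof}
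Since $\rho'\le u(t,\rho)$, we have $\rho<R$ on $[t_0,T)$. Let $\chi$ be a smooth even cutoff supported in $[-1,1]$, equal to $1$ on $[0,\theta]$ and non-increasing on $(0,\infty)$. Put
$$\psi=\frac{\chi(x/\rho)}x,\qquad J=\int\psi\,\frac{(f_x-1)^2}f.$$
For $x>0$ we have $D_t\psi=-g\psi+\rho^{-1}\chi'(x/\rho)(g-\rho'/\rho)\le-g\psi$. Hence
$$J'\le-\Big(\frac{\rho'}\rho+\epsilon\rho\Big)J-\int_\R\psi(f_x-1)Hf_x.$$
Write $\psi=1/x-\psi_1$. The product identity for $H$, evaluated at $0$, gives $\int_\R(f_x-1)Hf_x/x=-\pi/2$. The function $\psi_1$ is smooth and equals $1/x$ for $|x|\ge\rho$. By scaling,
$$\Big|\partial_x\partial_y\frac{\psi_1(x)-\psi_1(y)}{x-y}\Big|\lesssim\frac1{\rho^2|xy|},\qquad|\psi_1''|\lesssim(\rho+|x|)^{-3}.$$
Symmetrizing and integrating by parts, we get $|\int_\R\psi_1f_xHf_x|\lesssim(A/\rho)^2$. Also $|\int_\R\psi_1Hf_x|=|\int_\R\psi_1''u|\lesssim A/\rho$, because $\int_0^xg\lesssim Ax$ by \eqref{BS}. Thus $(\rho J)'\le\rho(C-\epsilon\rho J)$, and $\rho J$ is bounded.

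For $x\le\theta\rho$, Cauchy-Schwarz and \eqref{average} give $|f(x)-x|^2\le J\int_0^xyf\lesssim x^3/\rho$. Then $\int_0^{\theta\rho}(f_x-1)^2\le J\sup_{[0,\theta\rho]}xf\lesssim\rho$.
\end{proof}

\subsection{Self-similar blow-up}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the scales are comparable.} By \eqref{BS} and \eqref{average},
$$g(x)\ge\frac2\pi\int_x^\infty k\ge A-\frac2\pi(2+F(0))x.$$
Fix $\delta\le\frac16$ so small that $g\ge\frac34A$ on $[0,\delta A]$ and $\delta A(0)<R(0)$. Since $A'/A\le\frac12A$, Lemma \ref{local} applies with $\rho=\delta A$ and $\theta=\frac12$. As $A\gtrsim L$, there is $c>0$ with
\begin{equation}\label{origin}
|\hk(y)-1|\lesssim y^{1/2},\qquad y\le c.
\end{equation}
By \eqref{apriori}, \eqref{average} and \eqref{origin}, $Q=\int(\hk-k_*)\,dy/y$ is bounded. So the length $\ell=Le^Q$ is comparable to $L$. It is unchanged if $L$ is replaced by any other number, and is therefore smooth in $t$. By \eqref{parts} and Lemma \ref{riccati}, with $b=A/\ell$,
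\begin{equation}\label{ell}
\frac{\ell'}\ell=A-2L\cB(\hk),\qquad\frac{b'}b=-\frac A2-\frac{P(t,0)}A+2L\cB(\hk).
\end{equation}
Since $\sqrt\cB$ is a norm, Proposition \ref{coercive} and \eqref{stars} give
\begin{equation}\label{Bclose}
|2\cB(\hk)-1/\lambda|\lesssim\sqrt\cD+\cD.
\end{equation}
Hence $b'/b\le\ell(C-b/2)+CL\cD$. By \eqref{apriori}, $b$ is bounded. Thus $A$, $L$ and $\ell$ are comparable.

\emph{Step 2: the rescaled time is infinite.} Let $\tau=\int_0^t\ell$. Then $\int\cD\,d\tau<\infty$, and $|\log\ell|+\int_0^tA\lesssim1+\tau$ by \eqref{ell} and \eqref{Bclose}. On $[0,\delta A/2]$ we use Lemma \ref{local} and $f_x^2/f\ge2k_x+k/x$. Then \eqref{fisher} yields
\begin{equation}\label{outer}
\int_{\delta A/2}^\infty\frac{f_x^2}f\le I(t)-\log A+C\lesssim1+\tau.
\end{equation}
Suppose $\tau$ stays bounded. Then $\ell$ is comparable to $1$, so $T<\infty$. By \eqref{mass} with $x_0=0$, $\int f$ is bounded. By \eqref{fisher}, \eqref{outer} and Lemma \ref{local}, so are $\|f\|_\infty$ and $\|f\|_{H^1}$. This is a contradiction. Hence $\tau\to\infty$ as $t\to T$.

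\emph{Step 3: the entropy tends to zero.} Let $\eta>0$ be small. By \eqref{origin} and $\int\hk\lesssim1$, the regions $y<\eta$ and $y>1/\eta$ contribute $O(\eta)$ to $F$. So $F\le C\eta+C_\eta\cD$ by Proposition \ref{coercive}. Since $\liminf\cD=0$ and $F$ is monotone, $F\to0$. By Cauchy-Schwarz and \eqref{origin}, $\hk\to k_*$ in $L^1(dy/y)$. In particular $\ell/L\to1$ and $\liminf b\ge A_*$.

\emph{Step 4: the rate of blow-up.} Let $\hat g$ correspond to $\hk$. By Step 3 and \eqref{BS}, $\hat g-\hat g(0)\to g_*-A_*$ in $L^1_{loc}$. Lower semicontinuity of the $\dot H^{1/2}$ seminorm gives $\liminf P(t,0)/L^2\ge P_*$. So for every $\eta>0$ and all large $\tau$,
$$\frac d{d\tau}\log b\le\Phi(b)+\eta+C_\eta\cD,\qquad\Phi(b)=\frac1\lambda-\frac b2-\frac{P_*}b.$$
By \eqref{stars}, $\Phi(A_*)=0$ and $\Phi'<0$ on $[A_*,\infty)$. As $\cD$ is integrable in $\tau$, we get $\limsup b\le A_*$. Hence $b\to A_*$, and consequently $\hk\to k_*$ in $L^1(dy)$ too.

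Now \eqref{ell}, \eqref{Bclose} and \eqref{stars} give $|\frac d{d\tau}\log\ell-c_*|\le\eta+C_\eta\cD$ for large $\tau$. Therefore $T-t=\int_\tau^\infty d\tau'/\ell$ is finite and $c_*(T-t)\ell\to1$. In particular $(T-t)A\to A_*/c_*$.

\emph{Step 5: uniform convergence inside the support.} From now on we rescale by $L_*=1/(c_*(T-t))$ instead of $L$, and write $\hat f=y\hk$. Still $\hk\to k_*$ in $L^1$. Since $(k_*-\hk)^+\to0$ in $L^2(0,1)$ and $\Gamma\ge0$, we have $\hat g\ge g_*-o(1)$ uniformly on $[0,1]$. Also $L_*'/L_*=c_*L_*$, $g_*>c_*$ on $[0,1)$, and $R>L=(1+o(1))L_*$. So for each $\theta'<1$, Lemma \ref{local} applies with $\rho=\theta'L_*$ and $t_0$ close to $T$. Thus $\hat f$ is bounded in $H^1_{loc}[0,1)$. It follows that $\hat f\to f_*$ locally uniformly on $[0,1)$, and $\hat g\to g_*$ locally uniformly on $(0,1)$.

\emph{Step 6: the edge and the tail.} Since $u_*'(1)<0$, we can fix $\theta_1\in(\frac12,1)$ with $u_*'<0$ on $[\theta_1,1]$ and $\int_{\theta_1}^1k_*<\pi c_*$. Let $\theta_2\in(\theta_1,1)$, and take $t_0$ close to $T$. Let $x_0(t)$ be the trajectory with $x_0(t_0)=\theta_1L_*(t_0)$. Rescaled trajectories solve $y'=L_*y(\hat g-c_*)$. After $t_0$ they therefore move to the right while in $[\theta_1,\theta_2]$, and $x_0\ge\theta_1L_*$.

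To the right of $x_0$, \eqref{mass} gives $M'\le c_*L_*M$, so $M\lesssim L_*$. By \eqref{fisher} and \eqref{outer}, $f^2\lesssim L_*\log L_*$ there. Hence $\hat f\to0$ uniformly in this region.

Next consider a trajectory to the left of $x_0$ with $y(t)\ge\theta_2$. It passed $\theta_1$ and $\theta_2$ at times $t_0\le t_1<t_2\le t$. By Step 5 and $f_*=\lambda(u_*-c_*y)$, the values of $f$ on it satisfy
$$\log\frac{f(t_2)}{f(t_1)}=\log\frac{f_*(\theta_2)}{f_*(\theta_1)}+\int_{\theta_1}^{\theta_2}\frac{c_*\,dy}{u_*-c_*y}+o(1)=\int_{\theta_1}^{\theta_2}\frac{u_*'\,dy}{u_*-c_*y}+o(1)<0,$$
where $o(1)\to0$ as $t_0\to T$. By the convexity in Lemma \ref{riccati}, $f$ decreases on this trajectory after $t_2$. So $f(t)\le f(t_2)\le2f_*(\theta_2)L_*(t)$.

We have shown $\limsup_{t\to T}\sup_{y\ge\theta_2}\hat f\le2f_*(\theta_2)$. Letting $\theta_2\to1$ and using Step 5 finishes the proof.
\end{proof}

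\subsection{Degenerate data}

\begin{proof}[Proof of Theorem \ref{degenerate}]
Now $k=O(x^2)$, so $G=\int k/x^2$ is finite. By \eqref{keq},
$$G'=-AG-\int k\Big(-2g'-\frac{A-g}x\Big)\frac{dx}x.$$
By \eqref{symbols} with $\zeta=i\xi$, the last quadratic form has symbol $\frac{3\xi}{4+\xi^2}\tanh\frac{\pi\xi}2\ge0$. Hence $G'\le-AG$. By \eqref{mass}, $M=\int f$ satisfies $M'\le\frac12AM$. So $M^2G$ is non-increasing, and H\"older's inequality shows that $A\le\frac2\pi(M^2G)^{1/3}$ is bounded. Thus $M$ is bounded on finite time intervals. By \eqref{fisher} with $a=0$, so are $\|f\|_\infty$ and $\|f\|_{H^1}$.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{kernels}. Put $r=\Gamma-\Theta$ and $w=\frac2\pi-r$, so that
\begin{gather}
\pi r(s)=s+\frac{(1-s)(2+s+s^2)}{2s}\Lambda(s),\label{r}\\
\pi w(s)=\sum_{j\ge1}\Big(\frac{4j}{4j^2-1}s^{2j+1}-\frac2{2j+1}s^{2j}\Big)\qquad(s<1).\label{w}
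\end{gather}

\begin{lem}\label{rw}
The following hold.
\begin{itemize}
\item[(i)] $\pi w\ge1.18s^3-\frac23s^2$ on $[0,1]$, and $\pi w\ge1$ on $[1,\infty)$. Hence $\frac\pi2r\le1.016$.
\item[(ii)] $\pi\int_{0.6}^1w\ge0.1303$.
\item[(iii)] $\pi\int sr^+(s)\,ds\le1.04$.
\end{itemize}
\end{lem}

\begin{proof}
(i) In \eqref{w}, each odd power dominates the next even one. So for $s\le1$,
$$\pi w\ge-\tfrac23s^2+s^3\big(\tfrac43-\tfrac25s+\tfrac8{15}s^2-\tfrac27s^3\big).$$
The bracket decreases to $\frac{124}{105}>1.18$. For $s\ge1$, \eqref{r} and $\Lambda\ge2/s$ give $\pi r\le1$. Finally $1.18s^3-\frac23s^2\ge-0.032$.

(ii) Direct integration gives $\pi\int_0^1w=\frac53+\frac43\log2-\frac{\pi^2}4>0.12346$. On $[0,0.6]$ the terms $j\ge3$ of \eqref{w} are negative, and the first two have total integral less than $-0.00687$.

(iii) We have $r>0$ on $[0,1]$. For $s>1$, $\pi r=\sum_{j\ge1}\frac{2s^{1-2j}}{2j-1}(\frac1s-\frac{2j}{2j+1})$, so $r\le0$ for $s\ge\frac32$. On $(1,\frac32)$,
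$$\pi r'=2+\frac2{s(1+s)}-(s+s^{-2})\Lambda\le3-1.88\log5<0,$$
and $0<\pi r(\sqrt2)<0.0166$. The primitive of $\pi sr$ vanishing at $0$ is
$$\frac{s^3-3s}4+\log|1-s^2|+\Big(s-\frac{s^2-1}4-\frac{s^4-1}8\Big)\Lambda(s),$$
which is less than $1.0377$ at $\sqrt2$. The interval $[\sqrt2,\frac32]$ adds at most $0.0166/8$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{kernels}]
\emph{Step 1: $W$ for $y\le y_0$.} Here $W=\frac2\pi y\artanh y+\int B\,d\nu-\int r(x/y)\,d\nu$. Since $B$ is non-increasing in $x$ and $k_*\le1-X$,
$$\int B\,d\nu\ge\int_0^1B\,dX\ge\frac2\pi Y\log\Big(0.136+\frac{0.6}Y\Big).$$
In the variable $X$, the measure $\nu$ has a decreasing density. By Lemma \ref{rw}, the function $\frac\pi2r^+(x/y)$ is at most $1.016$, and its integral in $X$ is at most $1.04Y$. Its $\nu$-integral is therefore at most that of $1.016\cdot\mathbf 1_{\{X\le X_1\}}$, where $X_1=1.04Y/1.016$. By Lemma \ref{shape}(c),
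$$\frac\pi2\int r(x/y)\,d\nu\le1.016\,(1.92X_1-0.92X_1^2)\le2Y-0.98Y^2.$$
Thus
$$\frac{\pi W}{2Y}\ge\frac{\artanh y}y+\log\Big(0.136+\frac{0.6}Y\Big)-2+0.98Y.$$
The right side is convex in $Y$. At $Y=\frac12$ its value is $0.0261\ldots$ and its derivative is $-0.062\ldots$. So it exceeds $0.01$ for $Y\le0.7$.

\emph{Step 2: $W$ for $y>1$.} By Lemma \ref{shape}(c), $m=\int X\,d\nu=\int_0^1k_*\,dX>\frac13$. By Lemma \ref{rw}(i) and Jensen's inequality,
$$W=\int\big(w(x/y)+X\beta\big)\,d\nu\ge\frac{1.18m^{3/2}-\frac23m}{\pi y^3},$$
and the numerator is positive because $1.18/\sqrt3>\frac23$.

\emph{Step 3: $W$ for $y_0<y<1$.} Here $W=\int w(x/y)\,d\nu$. We use Lemma \ref{shape}(a),(b) and Lemma \ref{rw}(i),(ii). The part $x>y$ contributes at least $k_*(y)$ to $\pi W$. On $0.6y<x<y$ we have $w\ge0$ and $\nu(x)\ge\nu(y)$, so this part contributes at least $0.1303\,y\nu(y)$. The loss from $x<0.6y$ is at most
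$$4Y\int_0^1s\big(\tfrac23s^2-1.18s^3\big)^+ds\le0.0136\,Y\le0.0223\,y\nu(y).$$
Hence $W\ge0.034\,y\nu(y)+k_*/\pi$. This completes the lower bound for $W$. Moreover $k_*(y)\le z\nu(y)$, so the weighted AM-GM inequality gives
\begin{equation}\label{Wedge}
\frac{zW}{Yk_*}\ge0.034+0.352z\ge0.107z^{1/4}.
\end{equation}

\emph{Step 4: the negative part.} If $K<0$, then $x<y$ and $-\pi K/y=\Lambda(y)-\Lambda(x/y)/x$. We have $\Lambda(y)\le\log\frac2z-\frac z2$, and
$$\frac{\Lambda(x/y)}x=2\sum_{j\ge0}\frac{X^jy^{-2j-1}}{2j+1}\ge2\sum_{j\ge0}X^j\Big(\frac1{2j+1}+z\Big)\ge2-\frac23\log\alpha+\frac{2z}\alpha.$$
Put $z=0.175\,\alpha^{2/3}v$. Since $\frac12+\frac2\alpha\ge\frac52\alpha^{-2/3}$ and $\log\frac2{0.175}-2<\frac7{16}$,
$$K^-\le\frac y\pi\,\gamma(v)\mathbf 1_{\{v<1\}},\qquad\gamma(v)=\log\frac1v+\frac7{16}(1-v).$$
One computes $\int_0^1v\gamma=\frac{31}{96}$ and
$$\int_0^1v^{3/4}\gamma^2=\frac{128}{343}+\frac78\Big(\frac{16}{49}-\frac{16}{121}\Big)+\frac7{330}<0.5645.$$
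Using $yk_*\le z$ and \eqref{Wedge}, we get
\begin{equation}\label{neg}
\int_{y_0}^1\Big(K^-k_*+\frac{(K^-)^2k_*}W\Big)dy\le\frac{31\cdot0.175^2}{96\pi}\alpha^{4/3}+\frac{0.5645\cdot0.175^{7/4}}{0.107\pi^2}\alpha^{7/6}\le0.0285\,\alpha.
\end{equation}

\emph{Step 5: the regular part.} Define $\mu\in(0,1)$ by $\alpha/X=0.864(\mu^{-2}-1)$. Then
$$\alpha=\frac{0.864(1-\mu^2)}{0.864+0.136\mu^2},\qquad0.864\le\frac\alpha{1-\mu}\le1.728,\qquad\frac{\alpha^2}{1-\mu}\le\frac{32}{27}.$$
With $\eta=6y/5$, the function $B_0=B\,\mathbf 1_{\{y<1\}}$ equals $\frac6{5\pi}[(1-\eta^2)^+-(1-\eta^2/\mu^2)^+]$. Direct integration, with Lemma \ref{shape}(c) in the first line, gives
\begin{align*}
\int B_0k_*&\ge\frac1\pi\Big(\frac23(1-\mu)-\frac8{45}(1-\mu^3)+\frac{115}{4536}(1-\mu^5)\Big),\\
\frac12\|B_0\|_*^2&=\frac{1-\mu}{\pi^2}\Big(\frac{12}{25}(2-\mu-\mu^2)+\frac6{125}(1+2\mu+2\mu^2)\Big).
\end{align*}
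Subtracting, and using $\mu+\mu^2\le\frac13+\frac74\mu^2$ in the last step, we find
$$\frac{\int B_0k_*-\frac12\|B_0\|_*^2}{1-\mu}\ge0.0615-(\mu+\mu^2)(0.0097-0.008\mu^2)\ge0.054.$$
The part $y>1$ adds $\frac{17}{300}(\frac2{3\pi})^2\alpha^2\le0.0026\,\alpha^2$ to $\frac12\|B\|_*^2$. Together with \eqref{neg},
$$\frac{V-U}{1-\mu}\ge0.054-0.0026\cdot\frac{32}{27}-0.0285\cdot1.728>0.001.$$
Since $0\le U\lesssim1-\mu$ and $1-\mu$ is comparable to $\alpha$, the claims on $V$ and $U$ follow.
\end{proof}

\end{document}
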